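\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newcommand{\para}[1]{\par\medskip\refstepcounter{subsection}%
  \noindent\textbf{\thesubsection\ \ #1}\ \ignorespaces}
\newcommand{\done}{\hfill$\square$}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Np}{\mathbb{N}_{+}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}

\title{The high school identities are complete\\ up to cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Tarski's eleven high school identities, together with cancellation
of a common factor, imply every identity in $1$, addition, multiplication and
exponentiation that holds in the positive integers. Hence one further operation
and one further identity, $(xy)\div y=x$, suffice to derive them all. In the
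other direction, we prove that this equational theory has no basis in a bounded
number of variables, which strengthens Gurevi\v c's theorem that it has no
finite basis. We also show that cancellation of a common summand is not enough.
\end{abstract}

\section{Introduction}

\para{Tarski's problem.}
Let $\Np$ be the set of positive integers. Tarski asked whether every identity
of the algebra $(\Np,1,+,\cdot,\uparrow)$ follows from the \emph{high school
identities}, HSI for short:
\[
\begin{array}{rlcrl}
(1)& x+y=y+x          &\qquad& (7)& 1^x=1\\
(2)& x+(y+z)=(x+y)+z  && (8)& x^1=x\\
(3)& x\cdot 1=x       && (9)& x^{y+z}=x^yx^z\\
(4)& xy=yx            && (10)& (xy)^z=x^zy^z\\
(5)& x(yz)=(xy)z      && (11)& (x^y)^z=x^{yz}.\\
(6)& x(y+z)=xy+xz
\end{array}
\]
Wilkie~\cite{Wilkie} showed that the answer is no. His counterexample is
\begin{equation}\label{eq:wilkie}\tag{W}
(A^x+B^x)^y\,(C^y+D^y)^x=(A^y+B^y)^x\,(C^x+D^x)^y,
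\end{equation}
where $A=1+x$, $B=1+x+x^2$, $C=1+x^3$ and $D=1+x^2+x^4$. It is true because
$C/A=D/B=1-x+x^2$, a polynomial which no term denotes.

This leaves the question of what has to be added to HSI. Wilkie obtained a
complete system by adding a function symbol for every positive-valued polynomial
with integer coefficients, along with infinitely many axioms for these symbols.
Gurevi\v c~\cite{Gurevic} proved that in the original language no finite set of
identities will do.

\para{The missing law.}
Our main result, Theorem~\ref{thm:complete}, is that one law in the original
language is enough:
\begin{equation}\label{eq:cancel}\tag{C}
xz=yz\ \Longrightarrow\ x=y .
\end{equation}
For \eqref{eq:wilkie} this can be seen by hand. From $AD=BC$ we get
$C^x(A^x+B^x)=A^x(C^x+D^x)$, and the same with exponent $y$. So after
multiplication by $A^{xy}$, both sides of \eqref{eq:wilkie} become
$C^{xy}(A^x+B^x)^y(A^y+B^y)^x$, and we cancel $A^{xy}$. The theorem says that
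no other kind of step is ever needed, however deeply the exponentials are
nested.

\para{Two things that cannot replace it.}
Gurevi\v c's counterexamples are identities in one variable. His theorem
therefore leaves open whether HSI becomes complete after adding all true
identities in one variable, or in some other fixed number of variables.
Theorem~\ref{thm:variables} shows that it does not. Since $1-x+x^2$ involves a
subtraction, one might also try the additive law $x+z=y+z\Rightarrow x=y$.
Proposition~\ref{prop:additive} shows that this fails too.

\para{Sums of monomials.}
Every function defined by a term is a sum of \emph{monomials}. These are products
of variables and of powers $b^m$ in which $m\neq1$ is again a monomial. They are
linearly independent, so the term functions form a monoid semiring with its zero
removed. The difficulty is that the monoid is not free: \eqref{eq:wilkie} gives
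two factorisations of one monomial.

A model of \eqref{eq:cancel} can interpret quotients of term functions as bases
of powers, but in general not as exponents. We construct a basis for the group
generated by the monomials which respects this restriction. Its elements are the
variables and powers $p^m$, where $p$ is a quotient of term functions and $m$ is
itself a term function. The interpretation in the model is then defined on this
basis.

\para{Outline of the paper.}
Section~\ref{sec:terms} sets up term functions and their monomials.
Section~\ref{sec:frames} derives from Ax's theorem the independence lemma used in
both main proofs. Completeness is proved in Section~\ref{sec:complete}, and the
lower bound on the number of variables in Section~\ref{sec:variables}.
Section~\ref{sec:beyond} treats additive cancellation and the constant $0$, and
records the limits of the results.

\para{Related work.}
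The closest earlier work is Wilkie's completeness theorem~\cite{Wilkie}. The idea
of expanding term functions in a tower of algebraically independent powers $p^m$
comes from there and from Macintyre's proof that the equational theory is
decidable~\cite{Macintyre}. Lemma~\ref{lem:indep} is a variant of their
independence results, and the representation in \ref{par:wilkie} is essentially
Wilkie's. Henson and Rubel~\cite{HR} proved that HSI alone is complete for a
class of terms with restricted bases. Fiore, Di Cosmo and Balat~\cite{FDB}
studied \eqref{eq:wilkie} for arbitrary $A,B,C,D$ with $AD=BC$, and the
identities of Section~\ref{sec:variables} elaborate on the same mechanism. The
history is surveyed by Burris and Yeats~\cite{BY}. To my knowledge,
Theorems~\ref{thm:complete} and~\ref{thm:variables} have not appeared before.

\section{Term functions}\label{sec:terms}

\para{Terms and their functions.}\label{par:real}
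Fix a finite set of variables $X=\{x_1,\dots,x_n\}$, with $n\geq1$, containing
all variables under discussion. Terms are built from $X$ and $1$ by sum, product
and power. Put $U=(0,\infty)^n$. A \emph{positive function} is a real analytic
map $U\to(0,\infty)$. Each term defines a positive function, and we write $S$ for
the set of these \emph{term functions}.

An identity is \emph{true} if it holds in $\Np$. The two sides of a true identity
define the same function on $U$. To see this, recall Hardy's
theorem~\cite{Hardy}: a function of one real variable built from constants by
field operations, $\exp$ and $\log$, and defined for large arguments, is
eventually zero or eventually nonzero. If such a function is analytic on
$(0,\infty)$ and vanishes on $\Np$, it therefore vanishes identically. Apply this
to the difference of the two sides, one variable at a time.

\para{Monomials.}\label{par:mono}
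Let $M_0$ be the multiplicative monoid generated by $X$. Given $M_k$, let $S_k$
be the set of nonempty finite sums of elements of $M_k$. Let $M_{k+1}$ be the
monoid generated by $X$ and the functions
\[
b^m\qquad(b\in S_k,\ \ m\in M_k,\ \ m\neq1).
\]
Both sequences increase, and each $S_k$ is closed under sum and product. If
$b,e\in S_k$ and $e=\sum_j m_j$ with $m_j\in M_k$, then
$b^e=\prod_j b^{m_j}\in S_{k+1}$. Hence $S=\bigcup_k S_k$. We put
$M=\bigcup_k M_k$.

Term functions take positive integer values on $\Np^n$. So a product of term
functions equals $1$ only if every factor does.

\section{Independence}\label{sec:frames}

\para{Ax's theorem.}\label{par:ax}
We use Theorem~3 of Ax~\cite{Ax} in the following form. \emph{Let $f_1,\dots,f_N$
be real analytic functions on $U$ that are linearly independent over $\Q$ modulo
constants. Then}
\[
\operatorname{trdeg}_{\R}\R(f_1,\dots,f_N,e^{f_1},\dots,e^{f_N})
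\ \geq\ N+\operatorname{rank}(\partial f_i/\partial x_j).
\]
Here everything is computed in the fraction field of the ring of analytic
functions on $U$. The common constants of its derivations
$\partial/\partial x_j$ are the real numbers.

\para{Frames.}
A \emph{frame} is a pair $(T,\B)$ of sets of positive functions with the
following properties.
\begin{itemize}
\item[(F1)] $T$ contains $X$ and is algebraically independent over $\R$.
\item[(F2)] $\B$ is a subset of $\Q(T)$ containing $X$ and the prime numbers,
  $\B\cap T=X$, and $\B\cup T$ is multiplicatively independent.
\item[(F3)] There is a rank function $T\to\N$ such that each
  $\tau\in T\setminus X$ has the form $p^m$. Here $p\in\B$, the exponent $m\neq1$
  is a Laurent monomial in $T$, and $p$ and $m$ involve only elements of $T$ of
  smaller rank than $\tau$.
\end{itemize}

\para{Lemma.}\label{lem:indep}
\emph{Let $(T,\B)$ be a frame. Let $p$ range over $\B$, and $m$ over the Laurent
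monomials in $T$.}
\begin{itemize}
\item[(a)] \emph{The family of functions $m\log p$ is linearly independent over
  $\Q$.}
\item[(b)] \emph{The family consisting of $X$ and the functions $p^m$ with
  $m\neq1$ is algebraically independent over $\R$.}
\end{itemize}

\para{Proof.}
Let $\B'$ be $\B$ with the primes removed. Let $T^+$ be either $T$ or the family
in (b), which contains $T$. We first prove the following implication.
\begin{quote}
$(*)$ If the functions $\log p$ for $p\in\B'$ and $\log\tau$ for
$\tau\in T^+\setminus X$ are together $\Q$-linearly independent modulo constants,
then $T^+$ and the $\log p$ for $p\in\B'$ are together algebraically independent
over $\R$.
\end{quote}
By (F3), any finite subsets of $T^+$ and $\B'$ can be enlarged to finite subsets
$T^\circ$ and $\B^\circ$, both containing $X$, with two closure properties. First,
$\B^\circ\subset\Q(T^\circ)$. Second, each element of $T^\circ\setminus X$ is
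$p^m$, with $p$ prime or in $\B^\circ$, and $m$ a Laurent monomial in $T^\circ$.

Apply \ref{par:ax} to the logarithms of the elements of $\B^\circ$ and of
$T^\circ\setminus X$. Their number is $N=|\B^\circ|+|T^\circ|-n$. Their Jacobian
has rank $n$, because the $\log x_i$ are among them. These logarithms and their
exponentials lie in the field generated over $\R$ by $T^\circ$ and the $\log p$
for $p\in\B^\circ$. That field has $N+n$ generators and transcendence degree at
least $N+n$. This proves $(*)$.

The hypothesis of $(*)$ holds for $T^+=T$. Indeed, suppose that a Laurent
monomial in $\B'\cup T$ is constant. It lies in $\Q(T)$, so by (F1) it is a
positive rational number, hence a Laurent monomial in the primes. By (F2) all its
exponents are zero. Thus $T$ and the $\log p$ for $p\in\B'$ are algebraically
independent over $\R$.

Now suppose that $\sum c_{p,m}\,m\log p=c$, with $c_{p,m}\in\Q$ and $c\in\R$. By
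what was just shown, $c_{p,m}=0$ for $p\in\B'$, and
$\sum_{p\text{ prime}}c_{p,m}\log p=0$ for each $m\neq1$. The logarithms of the
primes are linearly independent over $\Q$. So $c_{p,m}=0$ unless $p$ is prime and
$m=1$, and if $c=0$ these coefficients vanish too. This proves (a). It also
verifies the hypothesis of $(*)$ for the second choice of $T^+$, which gives
(b).\done

\section{Completeness}\label{sec:complete}

A \emph{cancellative HSI-algebra} is an algebra $(H,1,+,\cdot,\uparrow)$ that
satisfies (1)--(11) and \eqref{eq:cancel}.

\para{Theorem.}\label{thm:complete}
\emph{An identity in $1,+,\cdot,\uparrow$ holds in $\Np$ if and only if it holds
in every cancellative HSI-algebra.}

\medskip
One direction is clear, since $\Np$ is such an algebra. For the other we need
frames whose elements are quotients of term functions. Let $G_k$ and $Q_k$ be the
multiplicative groups generated by $M_k$ and $S_k$ respectively. Let $R_k$ be the
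ring spanned over $\Z$ by $M_k$.

\para{Proposition.}\label{prop:tower}
\emph{There is an increasing sequence of frames $(T_k,\B_k)$ such that $T_k$ is a
basis of the abelian group $G_k$, the set $T_k\cup\B_k$ is a basis of $Q_k$, and}
\begin{equation}\label{eq:T}\tag{T}
T_0=X,\qquad T_{k+1}=X\cup\{\,p^m: p\in\B_k,\ m\in M_k,\ m\neq1\,\}.
\end{equation}

\para{Proof.}
For $k=0$, factorisation in $\Q[X^{\pm1}]$ maps $Q_0$ to the free abelian group on
the irreducibles of that ring, taken up to units. The kernel is
$\Q_{>0}\cdot G_0$. The image is a subgroup of a free abelian group, so it is
free. Let $\B_0$ consist of $X$, the primes, and elements of $Q_0$ lifting a basis
of the image.

Suppose that the frames have been constructed up to stage $k$, and define
$T_{k+1}$ by \eqref{eq:T}. It contains $T_k$. The elements of $M_k$ are Laurent
monomials in $T_k$, so Lemma~\ref{lem:indep}(b) shows that the functions listed in
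\eqref{eq:T} are distinct and algebraically independent over $\R$.

We check that $T_{k+1}$ generates $G_{k+1}$. It lies in $G_{k+1}$, because each
$p\in\B_k$ is a quotient of two elements of $S_k$. Conversely, expanding
$b\in Q_k$ in the basis $T_k\cup\B_k$ gives a finite product
\begin{equation}\label{eq:expand}\tag{E}
b=\prod_{p\in\B_k}p^{\,r_p(b)},\qquad r_p(b)\in R_k .
\end{equation}
If $m\in M_k\setminus\{1\}$, then $m\,r_p(b)$ is an integer combination of
elements of $M_k\setminus\{1\}$, by the last remark in \ref{par:mono}. Hence $b^m$
is a Laurent monomial in $T_{k+1}$, as required.

It remains to choose $\B_{k+1}$. Put $K=\Q(T_k)$ and $Z=T_{k+1}\setminus T_k$, and
let $\langle Z\rangle$ be the group generated by $Z$. The Laurent polynomial ring
$K[Z^{\pm1}]$ is factorial and contains $S_{k+1}$. Factorisation in it maps
$Q_{k+1}$ to a free abelian group. We claim that the kernel is
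$Q_k\times\langle Z\rangle$.

This group consists of units, so it lies in the kernel. Conversely, let
$f,f'\in S_{k+1}$ and suppose that $f/f'$ is a unit, say $f=\kappa gf'$ with
$\kappa\in K^\times$ and $g\in\langle Z\rangle$. Write
$f=\sum_h f_h\,h$ and $f'=\sum_h f'_h\,h$, with $h\in\langle Z\rangle$ and
coefficients in $K$. Both $f$ and $f'$ are sums of elements of
$G_{k+1}=G_k\times\langle Z\rangle$. So each nonzero coefficient is a nonempty sum
of elements of $G_k$. Multiplying by a common denominator from $M_k$ shows that
such a sum lies in $Q_k$. Choosing $h$ with $f'_h\neq0$, we get
$\kappa=f_{gh}/f'_h\in Q_k$. This proves the claim.

The image of $Q_{k+1}$ is again free. Form $\B_{k+1}$ by adding to $\B_k$ elements
of $Q_{k+1}$ lifting a basis of this image. These lifts, the set $Z$ and the set
$T_k\cup\B_k$ are disjoint, and together they form a basis of $Q_{k+1}$. This gives
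(F2). For (F3), let the rank of $\tau$ be the least $j$ with $\tau\in T_j$.\done

\para{Exponentiation of fractions.}\label{par:fractions}
Let $H$ be a cancellative HSI-algebra, and let $\widehat H$ be the group of
fractions of the commutative monoid $(H,\cdot,1)$. By \eqref{eq:cancel}, $H$ is a
submonoid of $\widehat H$. This is our only use of cancellation.

For $e\in H$, the map $h\mapsto h^e$ is a monoid endomorphism of $H$, by (7) and
(10). It extends uniquely to $\widehat H$. By (8), (9) and (11), the resulting map
from $H$ to the endomorphism ring of $\widehat H$ preserves $1$, sums and products.

\para{Proof of the theorem.}
Let $a_1,\dots,a_n\in H$. We construct maps $\varphi_k:S_k\to H$ preserving $1$,
sums and products, each extending the previous one, such that $\varphi_0(x_i)=a_i$
and
\begin{equation}\label{eq:pow}\tag{P}
\varphi_{k+1}(b^m)=\varphi_k(b)^{\varphi_k(m)}\qquad(b\in S_k,\ m\in M_k).
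\end{equation}
The map $\varphi_0$ is evaluation of polynomials, which is well defined by
(1)--(6).

Suppose that $\varphi=\varphi_k$ has been constructed. It extends to a group
homomorphism $\varphi:Q_k\to\widehat H$. The elements of $M_k$ are distinct Laurent
monomials in $T_k$, so they are linearly independent, and $R_k$ is the monoid ring
of $M_k$. By \ref{par:fractions}, $\widehat H$ is therefore an $R_k$-module in
which $m\in M_k$ acts by $h\mapsto h^{\varphi(m)}$. We write the action of
$r\in R_k$ as $h\mapsto h^{[r]}$.

By Lemma~\ref{lem:indep}(a), the exponents in \eqref{eq:expand} are unique. So each
$r_p:Q_k\to R_k$ is a group homomorphism. We claim that
\begin{equation}\label{eq:expandH}\tag{E$'$}
\varphi(b)=\prod_{p\in\B_k}\varphi(p)^{[r_p(b)]}\qquad(b\in Q_k).
\end{equation}
Both sides are multiplicative in $b$, so it suffices to check the basis
$T_k\cup\B_k$. For $b\in\B_k$ there is nothing to prove. Any other basis element is
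$p^m$ with $p\in\B_{k-1}$ and $m\in M_{k-1}$. Write $p$ as a quotient of two
elements of $S_{k-1}$ and apply \eqref{eq:pow} at the previous stage. This gives
$\varphi(p^m)=\varphi(p)^{[m]}$, which proves the claim.

Define a homomorphism $\psi:G_{k+1}\to\widehat H$ on the basis $T_{k+1}$ by
\[
\psi(x_i)=a_i,\qquad \psi(p^m)=\varphi(p)^{[m]} .
\]
By \eqref{eq:expandH} it agrees with $\varphi$ on $T_k$, and hence on $M_k$. For
$b\in S_k$ and $m\in M_k\setminus\{1\}$, equations \eqref{eq:expand} and
\eqref{eq:expandH} give
\[
\psi(b^m)=\prod_{p\in\B_k}\varphi(p)^{[m\,r_p(b)]}=\varphi(b)^{\varphi(m)} .
\]
The right-hand side lies in $H$. Thus $\psi$ restricts to a monoid homomorphism
$M_{k+1}\to H$. Since $M_{k+1}$ is linearly independent, this extends additively to
a map $\varphi_{k+1}:S_{k+1}\to H$ preserving $1$, sums and products. It extends
$\varphi_k$ and satisfies \eqref{eq:pow}, the case $m=1$ being (8).

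The union of the $\varphi_k$ is a map $\varphi:S\to H$. It preserves powers: if
$e=\sum_j m_j$ with $m_j\in M$, then \eqref{eq:pow} and (9) give
\[
\varphi(b^e)=\prod_j\varphi(b)^{\varphi(m_j)}=\varphi(b)^{\varphi(e)} .
\]
So the value of any term at $(a_1,\dots,a_n)$ is the image under $\varphi$ of its
function. By \ref{par:real}, the two sides of a true identity have the same
function. Hence they have the same value in $H$.\done

\para{Corollary.}\label{cor:twelve}
\emph{Every true identity in $1,+,\cdot,\uparrow$ can be derived in each of the
following systems.}
\begin{itemize}
\item[(a)] \emph{Equational logic with the axioms HSI and the extra rule: from
  $su=tu$ infer $s=t$.}
\item[(b)] \emph{Equational logic with a new binary symbol $\div$ and twelve
  axioms, namely HSI and $(xy)\div y=x$.}
\end{itemize}
\emph{Both systems are sound for $\Np$, with $x\div y=\lceil x/y\rceil$.}

\para{Proof.}
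Soundness is clear. The algebra of terms modulo derivability in (a) is a
cancellative HSI-algebra, so the theorem applies to it. Every model of the axioms
in (b) is cancellative, because $xz=yz$ gives $x=(xz)\div z=(yz)\div z=y$. Now use
the theorem and the completeness of equational logic.\done

\section{No basis in boundedly many variables}\label{sec:variables}

\para{The cyclic identities.}\label{par:cyclic}
Fix $d\geq3$, and take variables $x$, $y_i$ and $z_i$, with $i\in\Z/d$. Put
$Y=\prod_i y_i$ and $m_i=Y/y_i$. With $c(t)=1+t+t^2$, define
\begin{gather*}
A=(1+x)\prod_{l}(1+z_l),\qquad C_i=c(x)\,c(z_i)\,c(z_{i+1}),\\
u_j=(1-x+x^2)+z_j(1-z_j+z_j^2).
\end{gather*}
Both $(1+t)(1-t+t^2)$ and $c(t)(1-t+t^2)$ have nonnegative coefficients. Hence so
do $Au_j$ and $C_iu_j$ when $j\in\{i,i+1\}$. Writing out these polynomials, we
obtain terms
\[
F_{i,j}=\big((Au_j)^{m_i}+(C_iu_j)^{m_i}\big)^{y_i}\qquad(j\in\{i,i+1\}).
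\]
Put $q_i=A^{m_i}+C_i^{m_i}$. The function of $F_{i,j}$ is $q_i^{y_i}u_j^Y$. So the
identity
\begin{equation}\label{eq:cyclic}\tag{W$_d$}
\prod_i F_{i,i}=\prod_i F_{i,i+1}
\end{equation}
is true, both sides having the function
\[
W=\prod_i q_i^{y_i}\cdot\prod_j u_j^Y .
\]

\para{Theorem.}\label{thm:variables}
\emph{The identity \eqref{eq:cyclic} is not an equational consequence of the set of
all true identities in fewer than $d$ variables. Hence the equational theory of
$(\Np,1,+,\cdot,\uparrow)$ has no basis in a bounded number of variables.}

\medskip
The idea is that the $i$th factor has room for $u_i$ or for $u_{i+1}$, but not for
both. To pass from one side of \eqref{eq:cyclic} to the other, all $d$ factors must
change at once. To make this precise we use a second frame, built from irreducible
polynomials.

\para{The frame of irreducibles.}\label{par:wilkie}
Let $T^0=X$. Given $T^k$, let $\B^k$ be the set of irreducible elements of
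$\Z[T^k]$ that are positive functions and do not belong to $T^k\setminus X$. Let
$T^{k+1}$ consist of $X$ and all $p^m$, where $p\in\B^k$ and $m\neq1$ is a monomial
in $T^k$ with nonnegative exponents.

By induction, the pairs $(T^k,\B^k)$ form an increasing sequence of frames.
Condition (F1) comes from Lemma~\ref{lem:indep}(b), and (F2) from unique
factorisation. Irreducible polynomials stay irreducible when variables are added,
so $\B^k\subset\B^{k+1}$, and (F3) follows. The union $(T,\B)$ is again a frame.

A nonzero $f\in\N[T]$ is a positive function. Its irreducible factors have no zeros
on the connected set $U$, so they can be taken positive. Each of them then lies in
$\B$ or in $T\setminus X$. Therefore $f$ is a finite product
\[
f=\prod_{p\in\B}p^{\,v_p(f)},\qquad v_p(f)\in\N[T].
\]
The exponents are unique by Lemma~\ref{lem:indep}(a). If $m\neq1$ is a monomial in
$T$, this formula shows that $f^m$ is a monomial in $T$.

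By induction along \ref{par:mono}, every element of $M$ is now a monomial in $T$,
and $S\subset\N[T]\setminus\{0\}$. We record four consequences.
\begin{itemize}
\item[(i)] For $f,g\in S$ we have $v_p(fg)=v_p(f)+v_p(g)$ and
  $v_p(f^g)=g\,v_p(f)$.
\item[(ii)] Every monomial in $T$ that occurs in a term function lies in $M$, and so
  is a term function.
\item[(iii)] A sum of two term functions is not a monomial in $T$, since its
  coefficients add up to at least $2$.
\item[(iv)] Let $f\in\Z[x,z_1,\dots,z_d]$ be positive, and suppose that $f^m\in S$
  for some monomial $m$ in the $y_i$. Then $f$ has nonnegative coefficients. Indeed,
  substituting $1$ for each $y_i$ shows that $f\in S\subset\N[T]$.
\end{itemize}

The $u_j$ and $q_i$ are distinct elements of $\B$. The polynomial $u_j$ is positive.
It is irreducible because it is a monic quadratic in $x$ whose discriminant has odd
degree in $z_j$. The functions $A^{m_i}$ and $C_i^{m_i}$ are nonconstant squarefree
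monomials in $T$ with no variable in common. So their sum $q_i$ has degree one in
some variable, with coprime coefficients, and is irreducible. It follows that $W$ is
a product of $2d$ distinct elements of $T$, namely the $q_i^{y_i}$ and the $u_j^Y$.

\para{Factors of a term.}\label{par:factors}
Call a term \emph{trivial} if its function is $1$. The trivial terms are exactly the
constant $1$, the products of two trivial terms, and the powers with trivial base. A
\emph{proper power} is a term $b^e$ in which neither $b$ nor $e$ is trivial.

The list of \emph{factors} of a term is defined recursively. A trivial term has no
factors. For a nontrivial product, join the lists of its two arguments. For a
nontrivial power with trivial exponent, take the list of its base. Any other term is
its own single factor. Thus each factor is a variable, a sum or a proper power, and
the function of a term is the product of the functions of its factors.

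\para{Lemma.}\label{lem:type}
\emph{Let $t$ be a term with function $W$. Then $t$ has exactly $d$ factors, one for
each $i\in\Z/d$, and the $i$th is a proper power whose exponent has function $y_i$.
There is an $\varepsilon\in\{0,1\}$ such that, for every $i$, the $i$th factor has
function $q_i^{y_i}u_{i+\varepsilon}^Y$.}

\para{Proof.}
For $J\subset\Z/d$ put $u_J=\prod_{j\in J}u_j$. By unique factorisation in $\Z[T]$,
each factor of $t$ has a function of the form
\[
u_J^Y\prod_{i\in I}q_i^{y_i},
\]
with $I$ and $J$ not both empty. Each index lies in the set $I$ of exactly one
factor, and in the set $J$ of exactly one factor. Such a factor is not a variable,
and by (iii) it is not a sum. So it is a proper power. Let $b$ and $e\neq1$ be the
functions of its base and exponent.

If $I$ were empty, (iv) would show that $u_J$ has nonnegative coefficients. But its
coefficient of $x$ is $-|J|$. So $I$ is nonempty. By (i), $e$ divides $y_i$ in
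$\N[T]$ for each $i\in I$. Hence $I=\{i\}$, $e=y_i$, and
\[
b=q_i\,u_J^{m_i}=(Au_J)^{m_i}+(C_iu_J)^{m_i}.
\]
By (ii) and (iv), the polynomials $Au_J$ and $C_iu_J$ have nonnegative coefficients.
The coefficient of $x$ in $Au_J$ is $1-|J|$, so $|J|\leq1$. For $j\notin\{i,i+1\}$,
the coefficient of $z_j^2$ in $C_iu_j$ is $-1$. So $J\subset\{i,i+1\}$.

There are thus $d$ factors, and each must receive exactly one of the $d$ polynomials
$u_j$. If the $i$th receives $u_{i+1}$, then the next must receive $u_{i+2}$, and so
on around the cycle. Otherwise the $i$th receives $u_i$ for every $i$.\done

\para{Types.}\label{par:type}
We call $\varepsilon$ the \emph{type} of $t$. The two sides of \eqref{eq:cyclic} have
types $0$ and $1$.

Suppose that $t=t_1t_2$ has function $W$, with $t_1$ and $t_2$ nontrivial. The
function of $t_1$ is then $u_{I+\varepsilon}^Y\prod_{i\in I}q_i^{y_i}$, for a nonempty
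proper subset $I$ of $\Z/d$. Since $I\neq I+1$, this function determines the type of
$t$.

\para{Proof of the theorem.}
An equational derivation can be written as a finite chain of steps. Each step replaces
one occurrence of a subterm $\sigma s$ by $\sigma s'$, where $s=s'$ or $s'=s$ is an
axiom and $\sigma$ is a substitution. Let $X$ contain all variables of the chain and of
the axioms used. It suffices to prove the following: if $s=s'$ is a true identity in
fewer than $d$ variables, then such a step preserves the type of a term $t$ with
function $W$.

We use induction on the depth of the occurrence. Suppose first that it is not the whole
of $t$. Since $t$ has more than one factor, it is a product or a power with trivial
exponent. The step does not change the functions of its two arguments. If both
arguments are nontrivial, the type is preserved by \ref{par:type}. Otherwise the type
of $t$ is that of its nontrivial argument. That argument is either untouched or covered
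by the induction hypothesis.

Now let $t=\sigma s$. If $\sigma w$ is trivial for some variable $w$, replace $w$ by $1$
in $s$ and $s'$. The identity remains true, and the types of $\sigma s$ and $\sigma s'$
do not change. So assume that no $\sigma w$ is trivial. By the description of trivial
terms in \ref{par:factors}, a subterm of $s$ or $s'$ is then trivial exactly when its
image under $\sigma$ is. Consequently the factors of $\sigma s$ arise in two ways:
\begin{itemize}
\item a factor $s_0$ of $s$ that is not a variable contributes the single factor
  $\sigma s_0$;
\item a factor $w$ of $s$ that is a variable contributes all factors of $\sigma w$, of
  which there is at least one.
\end{itemize}
The same description applies to $s'$, and to all subterms of $s$ and $s'$.

By Lemma~\ref{lem:type}, a factor of $s$ that is not a variable is a proper power $b^e$
such that $\sigma e$ has function $y_i$ for some $i$. As $y_i$ is irreducible,
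$\sigma e$ has exactly one factor. This factor is not a sum, by (iii). It is not a
proper power, by (i) and $v_{y_i}(y_i)=1$. Hence $e$ has exactly one factor, this factor
is a variable $w'$, and $\sigma w'$ has function $y_i$. In particular the function of
$e$ is $w'$.

Different factors $b^e$ of $s$ have different indices $i$, so they require different
variables $w'$. There are fewer than $d$ variables in $s$, while $\sigma s$ has $d$
factors. Therefore some factor of $s$ is a variable $w$.

Let $f$ be the common function of $s$ and $s'$. By (i), the contribution of a factor
$b^e$ to $v_w(f)$ is divisible by a variable, so it has no constant term. Thus the
constant term of $v_w(f)$ is the number of times $w$ occurs as a factor of $s$. The same
reasoning applies to $s'$, because $\sigma s'$ also has function $W$. So $w$ is a factor
of $s'$ as well.

It follows that $\sigma s$ and $\sigma s'$ have the factors of $\sigma w$ in common. By
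Lemma~\ref{lem:type}, a single factor determines the type. So the two types are
equal.\done

\section{Beyond multiplicative cancellation}\label{sec:beyond}

\para{Proposition.}\label{prop:additive}
\emph{There is an algebra satisfying HSI and the law $x+z=y+z\Rightarrow x=y$ in which
the true identity \eqref{eq:cyclic} fails.}

\para{Proof.}
Form $\widetilde M$ from $M$ by replacing $W$ with two copies $W_0$ and $W_1$, and let
$\pi:\widetilde M\to M$ be the projection. We lift the multiplication of $M$ to
$\widetilde M$, with $1$ as unit. A choice is needed only when $f,g\neq1$ and
$\pi(f)\pi(g)=W$. In that case choose terms $t_1,t_2$ with functions $f,g$, and put
$fg=W_\varepsilon$, where $\varepsilon$ is the type of $t_1t_2$. By \ref{par:type} this
does not depend on the terms chosen.

The product is commutative. Associativity needs checking only for three elements
different from $1$ whose product in $M$ is $W$. There it holds because the type of
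$t_1t_2t_3$ does not depend on the bracketing.

Let $H$ be the monoid semiring $\N[\widetilde M]$ with zero removed. It is additively
cancellative and satisfies (1)--(6), and $\pi$ extends additively to a map $H\to S$. If
$b\in S$ and $m\in M\setminus\{1\}$, then $b^m\in M$. Moreover $b^m\neq W$ by
\ref{par:wilkie}(i), since the $y_i$ have no common divisor. So we can define powers in
$H$ by
\[
b^1=b,\qquad b^m=\pi(b)^{\pi(m)}\quad(m\in\widetilde M,\ m\neq1),\qquad
b^{\sum_j m_j}=\prod_j b^{m_j}.
\]

Laws (7)--(9) are immediate. Law (10), and then law (11), reduce to the case of
exponents in $\widetilde M$. They are clear when an exponent is $1$. Otherwise both
sides are elements of $\widetilde M$ with the same image in $M\setminus\{W\}$, so they
are equal. Finally, if each variable is interpreted as itself, the two sides of
\eqref{eq:cyclic} evaluate to $W_0$ and $W_1$.\done

\para{Adding zero.}
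The equational theory of $(\N,0,1,+,\cdot,\uparrow)$, with $0^0=1$, also has no finite
basis~\cite{DD}. Theorem~\ref{thm:complete} gives a finite set of universal sentences
that implies it. Require that the nonzero elements form a cancellative HSI-algebra, and
that
\[
x+0=0+x=x,\qquad x\cdot0=0\cdot x=0,\qquad x^0=1,\qquad
x\neq0\Rightarrow0^x=0 .
\]
Take an identity of $\N$ and an assignment in a model of these sentences. Substitute $0$
for the variables assigned zero. The displayed rules reduce each side either to $0$ or
to a term without $0$. The same reduction is valid in $\N$ when the remaining variables
are positive. So either both sides reduce to $0$, or they reduce to the two sides of a
true identity, to which Theorem~\ref{thm:complete} applies.

\para{Limits of the results.}
Corollary~\ref{cor:twelve} uses $\div$ as an auxiliary symbol. We do not claim that the
twelve axioms prove every true identity in which $\div$ itself occurs.

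Nor does Theorem~\ref{thm:complete} extend from identities to implications between
equations. For polynomial terms $f$ and $g$, the implication $f=g\Rightarrow1=1+1$ holds
in $\Np$ exactly when $f=g$ has no solution there. By Matiyasevich's
theorem~\cite{Mat}, the set of such valid implications is not recursively enumerable, so
no sound recursive set of axioms proves them all.

\end{document}
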